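# Which algebraic stacks satisfy Tannaka duality?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quasi-compact quasi-separated algebraic stack satisfies Tannaka duality for its derived category if and only if it has affine stabilizers. For the abelian category of quasi-coherent sheaves the answer is different: if the diagonal is separated, duality holds if and only if the diagonal is quasi-affine. No noetherian, tameness or compact generation hypothesis is needed. It follows that every quasi-separated algebraic stack with affine stabilizers satisfies fpqc descent, and that its formal points algebraize over every adically complete ring.

## 1. Introduction

Chirvasitu and Johnson-Freyd [CJF] treat a presentable symmetric monoidal category as the ring of functions on an "affine 2-scheme". Their guiding principle is that all of algebraic geometry is 2-affine: maps to a stack should be the same as tensor functors out of its category of sheaves. We determine how far this principle holds.

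A *tensor functor* is a colimit-preserving symmetric monoidal functor. For an algebraic stack $X$, let $D(X)$ be its quasi-coherent derived $\infty$-category and $\mathrm{QCoh}(X)$ its heart. For a ring $R$, define

- $X^{\rm ab}(R)$ to be the groupoid of tensor functors $\mathrm{QCoh}(X)\to \mathrm{Mod}_R$;
- $X^{\rm der}(R)$ to be the space of tensor functors $D(X)\to D(R)$ that preserve connective objects.

Both are fpqc sheaves in $R$. Pullback gives maps $X\to X^{\rm ab}$ and $X\to X^{\rm der}$. *Tannaka duality* asserts that the relevant map is an equivalence. It then holds with $\operatorname{Spec}R$ replaced by any stack, by passing to limits.

### Previous results

Lurie [Lu] proved abelian duality for quasi-compact stacks with affine diagonal, restricted to "tame" functors. Unrestricted duality was proved for quasi-compact quasi-separated (qcqs) schemes by Brandenburg and Chirvasitu [BC], and for stacks with affine diagonal and the resolution property by Schäppi [Sc]. Bhatt [Bh] proved the derived form for qcqs algebraic spaces. Bhatt and Halpern-Leistner [BHL] proved it for stacks with quasi-affine diagonal, under finiteness or compact generation hypotheses.

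The strongest results I know are the following.

- **Stefanich** [St1]: for quasi-compact $X$, derived duality holds if the diagonal is quasi-affine, and abelian duality holds if the diagonal is affine. The recent analogues for animated rings [MS] also assume at least a quasi-affine diagonal.
- **Hall and Rydh** [HR]: if $X$ is noetherian with affine stabilizers, abelian duality holds for *excellent* $R$ and functors that *preserve coherent sheaves*. They also show that affine stabilizers are necessary for abelian duality.

As Hall and Rydh stress, stacks of singular curves and stacks from log geometry often have affine stabilizers without having quasi-affine, or even separated, diagonal.

### New results

In Theorems A and B, $X$ is a quasi-separated algebraic stack that is either quasi-compact or locally noetherian.

**Theorem A.** *The map $X\to X^{\rm der}$ is an equivalence if and only if $X$ has affine stabilizers.*

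**Theorem B.** *If $X$ has quasi-affine diagonal, then $X\to X^{\rm ab}$ is an equivalence. Conversely, if $X$ has separated diagonal and $X(R)\to X^{\rm ab}(R)$ is faithful for every ring $R$, then $X$ has quasi-affine diagonal.*

**Corollary C.** *Let $X$ be any quasi-separated algebraic stack with affine stabilizers.*

1. *$X$ is a stack for the fpqc topology.*
2. *If $R=\lim R/I^n$ for an ideal $I$, then $X(R)\simeq\lim X(R/I^n)$.*
3. *If $X$ is noetherian and $T$ is a locally noetherian algebraic stack, then $\mathrm{Hom}(T,X)$ is equivalent to the groupoid of right exact symmetric monoidal functors $\mathrm{Coh}(X)\to\mathrm{Coh}(T)$.*

For general stacks with affine stabilizers, all three statements were known only under noetherian and excellence (or G-ring) hypotheses [HR, §1]. Theorem B shows that the Hall–Rydh theorem does not extend to arbitrary test rings.

**Example.** Over a field, form $X$ from $[\mathbb A^2/\mathbb G_m^2]$ by identifying its two open substacks $[\mathbb A^1/\mathbb G_m]$. This is the Artin fan of a nodal divisor. The space $G=\mathbb A^2\times_X\mathbb A^2$ is the separated toric variety with maximal cones
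$$\langle(e_1,e_1),(e_2,e_2)\rangle,\qquad \langle(e_1,e_2)\rangle,\qquad \langle(e_2,e_1)\rangle .$$
A character $(m,n)$ is regular on $G$ exactly when $m_i+n_j\ge0$ for all $i,j$. It is nonzero on the stabilizer $\mathbb G_m^2$ of the origin only if $m=-n$, which forces $n_1=n_2$. So functions do not separate the points of this stabilizer, and $G$ is not quasi-affine.

Hence $X$ satisfies derived duality but is not 2-affine. The same holds for the stack of semistable curves of genus $g\ge2$, whose diagonal is separated but not quasi-affine [AK, §2.2].

### Method and scope

The usual method pulls an atlas $W\to X$ back along a tensor functor $F$ by taking a relative spectrum. This requires a quasi-affine atlas. For Theorem A we instead study the class of $R$-algebras over which $F$ lifts to $W$. Section 4 shows that a few closure properties force such a class to contain an étale cover. The difficult one is compatibility with filtered colimits, and Section 5 supplies it.

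We treat classical algebraic stacks only, whereas [St1] also covers spectral and fpqc-algebraic stacks. We do not classify the stacks with non-separated diagonal that satisfy abelian duality.

## 2. Conventions and quoted results

Rings are ordinary commutative rings unless called derived or $E_\infty$. Algebraic stacks are as in [SP], and noetherian stacks are qcqs. Indexing is homological: $D_{\ge0}$ is connective and $D_{\le0}$ is coconnective.

For a representable qcqs morphism, derived pushforward preserves colimits, satisfies the projection formula, and commutes with Tor-independent base change. Over a quasi-compact base it has finite cohomological dimension. On a qcqs stack, $R\Gamma$ commutes with filtered colimits in $D_{\le n}$.

We use the following results.

**(Q1)** Let $\mathcal A$ be a commutative algebra in $\mathcal C$. Extending a tensor functor $F:\mathcal C\to\mathcal D$ to $\mathrm{Mod}_{\mathcal A}(\mathcal C)$ is the same as giving an algebra map $F\mathcal A\to 1$ ([HA, §4.8.5], [Br, Prop. 5.3.1]).

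**(Q2)** A qcqs algebraic stack is a cofiltered limit, with affine transition maps, of stacks of finite presentation over $\mathbb Z$. Its quasi-coherent sheaves are filtered colimits of finitely presented ones [Ry2].

**(Q3)** Let $X$ be qcqs with affine stabilizers and let $k$ be a field. Every map $\operatorname{Spec}k\to X$ is quasi-affine ([Ry1, Thm. B.2], [HR, §1]). It is affine if $X$ has quasi-affine diagonal [HR, §4]. If $X$ is nonempty, reduced and noetherian, it has a nonempty open substack with affine diagonal [HR, §8].

**(Q4)** For a qcqs algebraic space $Y$, the space of all tensor functors $D(Y)\to D(R)$ is $Y(R)$ [Bh, Thm. 1.5].

**(Q5)** Derived rings are the algebras for the monad $\mathrm{LSym}$ on $D(\mathbb Z)$, which preserves sifted colimits. They form a presentable $\infty$-category and have a graded variant. The forgetful functor $\Theta$ to $E_\infty$-$\mathbb Z$-algebras preserves limits and colimits [Ra, §§4.2–4.3, Prop. 4.2.27].

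**(Q6)** Totalization identifies cosimplicial rings, localized at quasi-isomorphisms, with coconnective derived rings [MM]. Cosimplicial rings form a combinatorial model category [To, §2.1]. So every diagram of coconnective derived rings indexed by a poset comes from a diagram of cosimplicial rings [HA, 1.3.4.25].

**(Q7)** On a noetherian stack, every bounded object of $D(X)$ is a filtered colimit of bounded coherent complexes. Indeed, $\mathrm{QCoh}(X)=\operatorname{Ind}\mathrm{Coh}(X)$, and maps out of a bounded coherent complex commute with filtered colimits in each $D_{\le n}$. So the counit of $\operatorname{Ind}D^b_{\rm coh}(X)\rightleftarrows D(X)$ is an equivalence on the heart, and hence on all bounded objects.

## 3. Reductions, and points over fields

In this section $X^?$ denotes either $X^{\rm ab}$ or $X^{\rm der}$. The first two lemmas are standard in substance. The second is the tensor localization of [BC] and [HR].

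**Lemma 3.1.** *Let $Y=\operatorname{Spec}_X\mathcal A$. The fibre of $Y^?(R)\to X^?(R)$ over $F$ is the set of $R$-algebra maps $\pi_0F\mathcal A\to R$. In particular, $Y\simeq X\times_{X^?}Y^?$.*

*Proof.* Apply (Q1). In the derived case $F\mathcal A$ is connective, so its maps to $R$ are those of $\pi_0F\mathcal A$. Any extension of $F$ preserves connective objects, because $D(Y)_{\ge0}$ is generated under colimits by pullbacks of connective objects. ∎

Since $(\operatorname{Spec}\mathbb Z)^?$ is a point, $W^?=W$ for every affine scheme $W$.

**Lemma 3.2.** *Let $I\subset\mathcal O_X$ be a quasi-coherent ideal of finite type, and let $j:U\to X$ be the complement of $V(I)$. Then $U^?(R)\to X^?(R)$ is fully faithful, with image the functors $F$ such that $\pi_0F(\mathcal O/I)=0$. In particular, $U\simeq X\times_{X^?}U^?$.*

*Proof.* The functor $j^*$ is a symmetric monoidal localization. This gives full faithfulness, and the condition is clearly necessary.

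Assume the condition. The ring $F(\mathcal O/I)$ is then zero, so $F$ kills all $\mathcal O/I$-modules. A quasi-coherent sheaf vanishing on $U$ is a filtered union of iterated extensions of such modules, so $F$ kills it too. We must show that $F$ inverts every map that $j^*$ inverts.

*Derived case.* Suppose $j^*M=0$. Then $F$ kills $\tau_{\le n}M=\operatorname{colim}_m\tau_{\ge-m}\tau_{\le n}M$. Thus $FM=F\tau_{>n}M$ is $n$-connective for every $n$, and so vanishes. The induced functor on $D(U)$ preserves connective objects, since a connective $N$ equals $j^*\tau_{\ge0}Rj_*N$.

*Abelian case.* By right exactness, $F$ inverts surjections whose kernel vanishes on $U$. Using filtered colimits, it remains to treat an inclusion $M\subset N$ with $I^nN\subset M$. The map $FM\to FN$ is surjective. Since $F(\mathcal O/I^n)=0$, some $a\in F(I^n)$ maps to $1\in R$. Then
$$FN\xrightarrow{a\otimes-}F(I^n\otimes N)\longrightarrow FM$$
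is a left inverse. ∎

**Lemma 3.3.** *It is enough to prove the sufficiency statements in Theorems A and B for $X$ of finite presentation over $\mathbb Z$.*

*Proof.* Suppose $X$ is locally noetherian. For each quasi-compact open $U$, let $I_U$ be the ideal of its reduced complement. The filtered colimit of the sheaves $\mathcal O/I_U$ is zero. So for any $F$, one of the rings $\pi_0F(\mathcal O/I_U)$ is zero. By Lemma 3.2, $X^?(R)$ is the union of the $U^?(R)$, just as $X(R)$ is the union of the $U(R)$. We may therefore assume that $X$ is qcqs.

Write $X=\lim X_\lambda$ as in (Q2). By Lemma 3.1, it suffices to show that some $X_\lambda$ inherits the hypothesis on $X$. Choose a smooth affine cover of one term, and pull it back to affine covers $W_\lambda\to X_\lambda$ and $W\to X$.

The diagonal of $X$ is quasi-affine exactly when $W\times_XW$ is a quasi-affine scheme. By standard limit arguments, this property passes to $W_\lambda\times_{X_\lambda}W_\lambda$ for large $\lambda$.

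Now suppose $X$ has affine stabilizers. Let $N_\lambda\subset W_\lambda$ be the set of points with non-affine stabilizer in $X_\lambda$. It is closed in the constructible topology, since affineness of a fibre spreads out over a dense open subset of the closure of the point. Affine morphisms induce closed immersions of stabilizers, so the $N_\lambda$ form an inverse system.

The stabilizer at a point of $W$ is the intersection of the stabilizers at its images. By noetherianity it equals one of them. Thus $\lim N_\lambda=\emptyset$, and by compactness some $N_\lambda$ is empty. ∎

**Standing notation.** For the sufficiency proofs, $X$ is of finite presentation over $\mathbb Z$ and has affine stabilizers. Fix a smooth surjection $p:W=\operatorname{Spec}A\to X$, and put
$$G=W\times_XW,\qquad B=Rp_*\mathcal O_W,\qquad \mathcal B=\pi_0B.$$
For $F\in X^?(R)$ and an $R$-algebra $R'$, let $P_F(R')$ be the fibre of $W(R')\to X^?(R')$ over $F\otimes_RR'$. A point of $P_F(R')$ is a map $A\to R'$ together with an isomorphism of tensor functors
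$$F(-)\otimes_RR'\simeq p^*(-)\otimes_AR'.\tag{1}$$

Points of $X$ lift to $W$ étale locally, and isomorphisms form sheaves. Hence:

$$\text{if } G\to W\times_{X^?}W\text{ is an equivalence, then }X\to X^?\text{ is fully faithful.}\tag{2}$$

**Lemma 3.4.** *If $k$ is a field and $F\in X^?(k)$, then $P_F$ has a point over some extension field of $k$.*

*Proof.* Replace $X$ by a minimal closed substack to which $F$ lifts, and $W$ by its pullback. For every nonzero ideal $I$, the quotient $\pi_0F(\mathcal O/I)$ of $k$ is then zero, by Lemma 3.1. By Lemma 3.2, $F$ lifts to the complement of $V(I)$.

Since $F$ cannot lift to the empty stack, $X$ is nonempty and reduced. Moreover, $F$ lifts to every nonempty open substack. Using (Q3), shrink $X$ so that it has affine diagonal, and replace $W$ by an affine cover of the corresponding open subscheme.

Now $p$ is affine, so by Lemma 3.1 it suffices to prove $\pi_0F\mathcal B\neq0$. In the derived case $\pi_0F$ is a tensor functor on $\mathrm{QCoh}(X)$, so we need only treat the abelian case.

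Suppose $1=0$ in $F\mathcal B$. Then there is a coherent sheaf $K$ with $\mathcal O\subset K\subset\mathcal B$ such that $F\mathcal O\to FK$ is zero. The dual map $K^\vee\to\mathcal O$ factors as
$$K^\vee\otimes\mathcal O\to K^\vee\otimes K\to\mathcal O,$$
so $F$ sends it to zero. But this map is surjective, because the counit $p^*\mathcal B\to\mathcal O_W$ gives a retraction of $\mathcal O_W\to p^*K$. This contradicts the right exactness of $F$. ∎

## 4. A criterion for étale-local sections

**Proposition 4.1.** *Let $R$ be any ring. Let $\mathcal S$ be a class of $R$-algebras that contains every algebra receiving a map from a member of $\mathcal S$. Assume:*

- *(a) $\mathcal S$ is closed under products;*
- *(b) if a filtered colimit lies in $\mathcal S$, then so does one of its terms;*
- *(c) if $J\subset R'$ is an ideal with $J^2=0$ and $R'/J\in\mathcal S$, then $R'\in\mathcal S$;*
- *(d) every residue field of $R$ has a field extension in $\mathcal S$.*

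*Then $\mathcal S$ contains a faithfully flat étale $R$-algebra.*

*Proof.* Take the product of a set of representatives of the finitely presented members of $\mathcal S$. By (a) and (b), it receives a map from a finitely presented $E\in\mathcal S$. By (b) again, $\mathcal S$ consists exactly of the algebras receiving a map from $E$.

Write $E=R[x_1,\dots,x_n]/J$. By (c), there is an $R$-algebra map $E\to R[x]/J^2$, not necessarily a section of the projection. By (d), $\operatorname{Spec}E\to\operatorname{Spec}R$ is surjective.

These data descend to a finitely generated subring $R_0\subset R$. We obtain $E_0=R_0[x]/J_0$ with $E_0\otimes_{R_0}R=E$, such that $\operatorname{Spec}E_0\to\operatorname{Spec}R_0$ is surjective, together with an $R_0$-algebra map $E_0\to R_0[x]/J_0^2$.

The class of $R_0$-algebras receiving a map from $E_0$ again satisfies (c). Indeed, suppose $J'^2=0$ and a map $E_0\to R'/J'$ is given. Lifting the images of the $x_i$ gives a map $R_0[x]/J_0^2\to R'$, which we precompose with $E_0\to R_0[x]/J_0^2$.

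Let $\mathfrak m$ be a maximal ideal of $R_0$. Its residue field is finite, and $E_0$ has a point in a finite, hence separable, extension $k$ of that field. Choose an étale $R_0$-algebra $R_1$ with a maximal ideal $\mathfrak n$ over $\mathfrak m$ and residue field $k$.

By the previous paragraph, all the sets $\operatorname{Hom}_{R_0}(E_0,R_1/\mathfrak n^i)$ are nonempty. They are finite, so their inverse limit is nonempty. Thus $E_0$ has a point in the completion of $R_1$ at $\mathfrak n$. By Artin approximation [Ar, Thm. 1.10], it has a point in the henselization, and hence in an étale neighbourhood of $\mathfrak m$.

Finitely many such neighbourhoods cover $\operatorname{Spec}R_0$. Their disjoint union, base changed to $R$, is the required cover. ∎

## 5. Two finiteness results

The first result replaces tameness. Its proof uses trace-class maps, a standard device for rigid categories. It is related to the almost rigidity used in [St1] for quasi-affine diagonals.

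**Proposition 5.1.** *Let $F\in X^{\rm der}(R)$, with right adjoint $F_*$. For every ordinary $R$-module $C$, the natural map*
$$R\Gamma(W,p^*F_*C)=R\Gamma(X,B\otimes F_*C)\longrightarrow FB\otimes_RC$$
*is an equivalence. Consequently $F_*$ preserves filtered colimits of ordinary $R$-modules.*

*Proof.* Since $F$ preserves connective objects, $F_*$ preserves each $D_{\le n}$. Put $E=F_*C\in D(X)_{\le0}$. For $K\in D(X)$, let
$$t_K:K\otimes E\to F_*(FK\otimes C)$$
be the projection map. Fix $m\in\mathbb Z$ and put $N=B[m]$. We must show that $\pi_0R\Gamma(t_N)$ is bijective.

The functor $N\otimes-=Rp_*p^*(-)[m]$ sends $D_{\le0}$ into $D_{\le m}$. By (Q7), $N$ is a filtered colimit of bounded coherent complexes $K_j$. Let $\alpha:K\to N$ be one of the structure maps, and write $K^\vee=\underline{\rm Hom}(K,\mathcal O)$.

Formation of $K^\vee$ commutes with flat pullback, so the projection formula gives
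$$N\otimes K^\vee\simeq Rp_*\underline{\rm Hom}(p^*K,\mathcal O)[m]\simeq\underline{\rm Hom}(K,N).$$
Put $K'=\tau_{\ge-m}K^\vee$. Since $N\otimes\tau_{<-m}K^\vee$ lies in $D_{<0}$, the class of $\alpha$ lifts to a map $c:\mathcal O\to N\otimes K'$. Thus $\alpha$ is obtained by contracting $c$ with the pairing $K'\otimes K\to\mathcal O$.

The pairing and $c$, together with their images under $F$, give a commutative diagram
$$\begin{array}{ccccc}
K\otimes E&\to&\underline{\rm Hom}(K',E)&\to&N\otimes E\\
\downarrow{\scriptstyle t_K}&&\downarrow{\scriptstyle\simeq}&&\downarrow{\scriptstyle t_N}\\
F_*(FK\otimes C)&\to&F_*\underline{\rm Hom}(FK',C)&\to&F_*(FN\otimes C).
\end{array}$$
The horizontal composites are induced by $\alpha$. The middle arrow is an equivalence by adjunction.

Every element of $\pi_0(FN\otimes C)$ comes from some $\pi_0(FK_j\otimes C)$. The diagram therefore proves surjectivity.

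For injectivity, put $n=\max(m,0)$. Both $K'$ and $FK'$ are $(-m)$-connective, so both internal Homs lie in $D_{\le n}$. We may therefore replace the left column by the induced map
$$\tau_{\le n}(K\otimes E)\to F_*\tau_{\le n}(FK\otimes C),$$
which is natural in $K$.

Let $s\in\pi_0R\Gamma(N\otimes E)$ be in the kernel. We have $N\otimes E=\operatorname{colim}_j\tau_{\le n}(K_j\otimes E)$, and $R\Gamma$ preserves this colimit. So $s$ comes from some $s_j\in\pi_0R\Gamma(\tau_{\le n}(K_j\otimes E))$. The image of $s_j$ in $\pi_0(FK_j\otimes C)$ dies in the colimit, so it is zero after increasing $j$. The diagram for this $K_j$ gives $s=0$.

The last assertion follows because $p^*$ is conservative and preserves colimits. ∎

The second result is a compactness property of cohomology rings. A tensor functor is only known to respect $E_\infty$-structures, so we need compactness among $E_\infty$-algebras. Below, $\operatorname{Map}$ denotes maps of $E_\infty$-$\mathbb Z$-algebras. We call a functor on coconnective algebras *finitary* if it preserves filtered colimits.

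**Proposition 5.2.** *Let $Y$ be an algebraic space of finite presentation over $\mathbb Z$, and put $S=R\Gamma(Y,\mathcal O)$. Suppose that $Y(R)\to\operatorname{Map}(S,R)$ is an equivalence for every ring $R$. Then on coconnective $E_\infty$-$\mathbb Z$-algebras, the functor $h=\operatorname{Map}(S,-)$ is set-valued and finitary.*

*Proof.* **Step 1.** *For $n\ge0$, put $\Lambda_n=\Theta\,\mathrm{LSym}(\mathbb Z[-n])$. Then $\operatorname{Map}(\Lambda_n,-)$ is finitary.*

For an augmented $E_\infty$-$\mathbb Z$-algebra $\Lambda$, put $T\Lambda=L_{\Lambda/\mathbb Z}\otimes_\Lambda\mathbb Z$. This functor preserves colimits and sends the free algebra $\mathrm{Free}(M)$ to $M$.

By (Q5), $\mathbb Z\otimes_{\Lambda_{n+1}}\mathbb Z=\Lambda_{n}$. Also $\Lambda_0=\mathbb Z[t]$. Hence $T\Lambda_n=T(\mathbb Z[t])[-n]$. This complex is almost perfect, that is, bounded below with finitely generated homotopy groups [HA, 7.2.4.31, 7.4.3.18].

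Grade $\Lambda_n$ by giving the generator weight one. Its weight-zero part is $\mathbb Z$. We construct graded algebra maps $\Lambda^{(w)}\to\Lambda_n$ that are equivalences in weights $\le w$, starting from $\Lambda^{(0)}=\mathbb Z$.

Let $M_w$ be the weight-$w$ part of the fibre of $\Lambda^{(w-1)}\to\Lambda_n$, and set
$$\Lambda^{(w)}=\Lambda^{(w-1)}\otimes_{\mathrm{Free}(M_w)}\mathbb Z .$$
The nullhomotopy of $M_w\to\Lambda_n$ defines the map $\Lambda^{(w)}\to\Lambda_n$. The pushout changes nothing in weights below $w$, and in weight $w$ it takes the cofibre of the map from $M_w$. So the new map has the required property, and $\Lambda_n=\operatorname{colim}\Lambda^{(w)}$.

The attaching map $M_w\to T\Lambda^{(w-1)}$ vanishes for weight reasons. Hence $T\Lambda_n=\bigoplus_wM_w[1]$. It follows that every $M_w$ is almost perfect, and that all but finitely many lie in $D_{\ge1}$.

For coconnective $C$, the space $\operatorname{Map}(\Lambda^{(w)},C)$ is the fibre over zero of
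$$\operatorname{Map}(\Lambda^{(w-1)},C)\to\operatorname{Map}_{D(\mathbb Z)}(M_w,C).$$
The target is finitary in $C$ for all $w$, and is contractible for large $w$ independently of $C$. This proves Step 1.

**Step 2.** By (Q5), $\Theta$ has a right adjoint $Q$, and
$$\Omega^{\infty-n}QC=\operatorname{Map}(\Lambda_n,C).$$
For coconnective $C$, the space $\operatorname{Map}(\mathbb Z[t],C)$ is the set $\pi_0C$. Hence $QC$ is coconnective. By Step 1, $Q$ is finitary.

**Step 3.** For a cosimplicial ring $C^\bullet$, the hypothesis gives
$$h(\Theta\operatorname{Tot}C^\bullet)=\operatorname{Tot}Y(C^\bullet)=\operatorname{eq}\bigl(Y(C^0)\rightrightarrows Y(C^1)\bigr).$$
This is a set. Both this set and $\operatorname{Tot}C^\bullet$ commute with filtered colimits in $C^\bullet$. By (Q6), $h\Theta$ is therefore set-valued and finitary on coconnective derived rings. By Step 2, the same holds for $h\Theta Q$ on coconnective $E_\infty$-algebras.

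Finally, $S$ is a limit of rings, so $S=\Theta\widetilde S$ for a derived ring $\widetilde S$. The natural composite
$$h(C)=\operatorname{Map}_{\rm derived}(\widetilde S,QC)\to h(\Theta QC)\to h(C)$$
is the identity. So $h$ is a retract of $h\Theta Q$ and inherits both properties. ∎

## 6. Proof of Theorem A

### Sufficiency

We keep the standing notation. The link between affine stabilizers and statements like the next lemma also appears in [St2].

**Lemma 6.1.** *Let $V$ be $X$, or an affine scheme smooth over $X$. Let $q:Y=W\times_XV\to V$ be the projection. Then $D(Y)\simeq\mathrm{Mod}_{B|_V}(D(V))$.*

*Proof.* We have $Rq_*\mathcal O=B|_V$. By the projection formula and the Barr–Beck–Lurie theorem, it suffices to show that $Rq_*$ is conservative.

Suppose $Rq_*M=0$. Since $q$ is flat, base change shows that the derived restriction of $M$ to each fibre over a field has no cohomology. These fibres are quasi-affine schemes by (Q3), so the restrictions vanish. Thus the derived fibre of $M$ at every field-valued point of $Y$ is zero. Since $Y$ is noetherian, $M=0$ [Ne, Lemma 2.12]. ∎

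For $V$ affine, the lemma and (Q4) give
$$Y(R)\simeq\operatorname{Map}(R\Gamma(Y,\mathcal O),R).\tag{3}$$
So Proposition 5.2 applies to $Y$.

The lemma also gives
$$D(W)\otimes_{D(X)}D(W)\simeq\mathrm{Mod}_{p^*B}(D(W))\simeq D(G).$$
Mapping into $D(R)$ and using (Q4), we get $W\times_{X^{\rm der}}W\simeq G$. By (2), $X\to X^{\rm der}$ is fully faithful.

Fix $F\in X^{\rm der}(R)$. By full faithfulness and étale descent, it remains to show that $P_F$ has a point over an étale cover of $R$. By Lemma 6.1 and (Q1),
$$P_F(R')=\operatorname{Map}_{\mathrm{CAlg}(D(R))}(FB,R')=\operatorname{Map}_{\mathrm{CAlg}(D(X))}(B,F_*R').\tag{4}$$
We check the hypotheses of Proposition 4.1 for $\mathcal S=\{R':P_F(R')\ne\emptyset\}$. Condition (a) follows from (4), and condition (d) is Lemma 3.4.

*Condition (b).* Let $C$ be a coconnective commutative algebra in $D(X)$. Consider the sheaf
$$V\longmapsto\operatorname{Map}_{\mathrm{CAlg}(D(V))}(B|_V,C|_V)$$
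on the smooth site of $X$. Its value on an affine $V=\operatorname{Spec}A'$ is the fibre, over the structure map, of
$$\operatorname{Map}(R\Gamma(W\times_XV,\mathcal O),C|_V)\to\operatorname{Hom}(A',\pi_0C|_V).$$
By Proposition 5.2, this value is a set and is finitary in $C$.

The global sections of the sheaf are therefore the equalizer of two maps from its value on $W$ to its value on an affine étale cover of $G$. So they are also finitary in $C$. Together with Proposition 5.1 and (4), this shows that $P_F$ preserves filtered colimits of $R$-algebras.

*Condition (c).* Let $\bar R=R'/J$ with $J^2=0$, and let $y:FB\to\bar R$ be a point of $P_F$. The obstruction to lifting $y$ to $R'$ lies in $\operatorname{Ext}^1_{\bar R}(L,J)$ [HA, §7.4.1], where
$$L=L_{FB/R}\otimes_{FB}\bar R .$$

Put $S=p^*B=R\Gamma(G,\mathcal O)$. By (1), $FB\otimes_R\bar R\simeq S\otimes_A\bar R$. Hence $L=L_{S/A}\otimes_S\bar R$. By (3), the map $S\to\bar R$ is evaluation at a point $g\in G(\bar R)$. Thus $L=g^*\mathcal L$, where $\mathcal L\in D(G)=\mathrm{Mod}_S$ corresponds to $L_{S/A}$.

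Let $G'=\operatorname{Spec}S'\to G$ be étale. Then $S'\otimes_SS'=R\Gamma(G'\times_GG',\mathcal O)$. The diagonal is open and closed in $G'\times_GG'$, so multiplication $S'\otimes_SS'\to S'$ is projection onto a direct factor. Hence $L_{S'/S}=0$, and $\mathcal L|_{G'}=L_{S'/A}$.

The $E_\infty$ and algebraic cotangent complexes of a ring map agree in degrees $\le1$ [SAG, §25.3.5]. Since $A\to S'$ is smooth, $\mathcal L$ is an extension of a vector bundle in degree zero by an object of $D_{\ge2}$. The same is then true of $L$. So $\operatorname{Ext}^1(L,J)=0$, and $y$ lifts.

Proposition 4.1 now provides the étale cover. This proves sufficiency.

### Necessity

Let $k$ be algebraically closed, and suppose $x\in X(k)$ has non-affine stabilizer. As in [HR, Thm. 10.1], the stabilizer contains a nontrivial smooth connected subgroup $H$ with $\Gamma(H,\mathcal O)=k$ [DG, III.3.8]. Choose $a\in H(k)$ with $a\ne1$, and put $S=R\Gamma(H,\mathcal O)$.

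The tautological automorphism of $x$ over $H$ induces an automorphism of the tensor functor
$$D(X)\xrightarrow{x^*}D(k)\to\mathrm{Mod}_S\to D(H).$$
The last arrow is fully faithful, so this automorphism is already defined over $S$. Consequently the action of $g\in H(R)$ on $x^*(-)\otimes_kR$ depends only on the homotopy class of the $k$-algebra map $\mathrm{ev}_g:S\to R$.

Form the derived $k$-algebra $k\otimes_Sk$ using $\mathrm{ev}_1$ and $\mathrm{ev}_a$. Its bar filtration has graded pieces $(S/k)^{\otimes n}[n]$. These are coconnective because $S/k\in D_{\le-1}$. So $k\otimes_Sk$ is coconnective, and $k$ injects into its $\pi_0$.

By (Q6), $k\otimes_Sk$ maps to a nonzero ring $R$. Over $R$ the two evaluations are homotopic. So $a_R\neq1$ acts trivially, and $X(R)\to X^{\rm der}(R)$ is not an equivalence. ∎

## 7. Proof of Theorem B

All functors in this section are underived.

### Sufficiency

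Keep the standing notation, and assume that the diagonal is quasi-affine. Then $W$ is a quasi-compact open substack of $\operatorname{Spec}_X\mathcal B$. Its complement is $V(I)$ for an ideal $I\subset\mathcal B$ of finite type, because every ideal of $\mathcal B$ is a filtered union of such ideals.

Lemmas 3.1 and 3.2 give $W\simeq X\times_{X^{\rm ab}}W$, and hence $G\simeq W\times_{X^{\rm ab}}W$. By (2), $X\to X^{\rm ab}$ is fully faithful.

Fix $F\in X^{\rm ab}(R)$, and let $\mathfrak a\subset F\mathcal B$ be the image of $FI$. The same lemmas show that $P_F$ is the scheme
$$P_F=\bigcup_{f\in\mathfrak a}\operatorname{Spec}(F\mathcal B)[1/f].$$
By Theorem A, $X$ is an fpqc stack. So it suffices to prove the following two claims.

**Claim 1.** *For $f\in\mathfrak a$, the ring $R'=(F\mathcal B)[1/f]$ is flat over $R$.*

Over $R'$ we have the isomorphism (1). Under it, the map $F\mathcal B\otimes_RR'\to R'$ corresponds to the counit $p^*\mathcal B\to A$.

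Let $K\subset\mathcal B$ be coherent. The counit restricts to an element of $\operatorname{Hom}_A(p^*K,A)=p^*(K^\vee)$. Using (1), write its image in $F(K^\vee)\otimes_RR'$ as $\sum_{i=1}^n\varphi_i\otimes r_i$. Since (1) respects the pairing $K^\vee\otimes K\to\mathcal O$, the map $FK\to R'$ is
$$v\longmapsto\sum_i\langle\varphi_i,v\rangle\, r_i .$$
It therefore factors through $R^n$.

Any map from a finitely presented $R$-module to $R'$ factors through some $FK$, after multiplication by a power of the unit $f$. So it factors through a finite free module. By Lazard's criterion, $R'$ is flat.

**Claim 2.** *Finitely many of the schemes $\operatorname{Spec}(F\mathcal B)[1/f]$, with $f\in\mathfrak a$, jointly surject onto $\operatorname{Spec}R$.*

Suppose not. For each finite subset $\sigma\subset\mathfrak a$, choose a prime of $R$ missed by the schemes with $f\in\sigma$. By Lemma 3.4, there is a point of $P_F$ over this prime with values in a field $k_\sigma$. The corresponding map $w_\sigma:F\mathcal B\to k_\sigma$ kills $\sigma$.

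Let $k$ be the ultraproduct of the $k_\sigma$ along an ultrafilter containing all the sets $\{\sigma:\sigma\supset\sigma_0\}$. The induced ring map $w:F\mathcal B\to k$ kills $\mathfrak a$.

By (1), each $w_\sigma$ comes with a map $A\to k_\sigma$ and natural maps $FM\to p^*M\otimes_Ak_\sigma$, compatible with units and tensor products. The maps $A\to k_\sigma$ define $y:\operatorname{Spec}k\to W\to X$.

Tensoring with a finitely presented module commutes with ultraproducts. So we obtain natural maps $\eta_M:FM\to y^*M$ for coherent $M$, again compatible with units and tensor products. They extend to all $M$ by filtered colimits. By construction, $w$ is the composite of $\eta_{\mathcal B}$ with $y^*\mathcal B\to k$.

By (Q3), $y$ is affine, so $\operatorname{Spec}k=\operatorname{Spec}_X\mathcal A$ with $\mathcal A=y_*\mathcal O$. Naturality of $\eta$ for $\mathcal B\to\mathcal A$ shows that $w$ factors through the ring map
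$$F\mathcal A\to y^*\mathcal A\to k .$$
But $\operatorname{Spec}k$ maps into $W$, so $I\otimes\mathcal A\to\mathcal A$ is surjective. Hence $\mathfrak a$ generates the unit ideal of $F\mathcal A$, contradicting $w(\mathfrak a)=0$.

This proves sufficiency.

### Necessity

Now let $X$ have separated diagonal, and suppose $X(R)\to X^{\rm ab}(R)$ is always faithful. This hypothesis passes to open substacks, and the conclusion can be checked on quasi-compact ones. So assume $X$ is qcqs.

Choose a smooth surjection $p:W=\operatorname{Spec}A\to X$. Let $s,t:G=W\times_XW\to W$ be the projections and $e:W\to G$ the unit. Regard $G$ as a space over $W$ through $t$. Consider the $A$-linear map
$$d:\Gamma(G,\mathcal O)\to\Omega:=e^*\Omega_{G/W}.$$

We claim that $d$ is surjective. Otherwise, embed its cokernel in an injective $A$-module $E$. This gives a nonzero map $\xi:\Omega\to E$ with $\xi d=0$.

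Let $R=A\oplus E$ be the trivial square-zero extension, and let $w\in W(R)$ be given by $A\subset R$. The tangent vector $\xi$ defines a point $g\in G(R)$ with $t(g)=w$ and $g\neq e(w)$. It satisfies
$$f(g)=f(e(w))+\xi(df)=f(e(w))\qquad\text{for all }f\in\Gamma(G,\mathcal O).\tag{5}$$
In particular $s(g)=w$. So $g$ is a nontrivial automorphism of $p(w)$.

Let $M$ be a finitely presented sheaf on $X$. Put $N=p^*M$, with descent isomorphism $\rho:s^*N\to t^*N$. For $v\in N$ and $\lambda\in\operatorname{Hom}_A(N,A)$, apply (5) to the matrix coefficient $(t^*\lambda)(\rho(s^*v))$. This shows that the element $gv-v\in N\otimes_AE$ is killed by $\lambda\otimes E$, for every $\lambda$.

The natural map
$$N\otimes_AE\to\operatorname{Hom}_A(\operatorname{Hom}_A(N,A),E)$$
is bijective. Indeed, both sides are right exact in $N$, since $E$ is injective, and they agree on finite free modules. Hence $gv=v$.

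By (Q2), $g$ acts trivially on the pullback of every quasi-coherent sheaf. This contradicts faithfulness, so $d$ is surjective.

Consider $\phi:W\to\operatorname{Spec}_Xp_*\mathcal O_W$. Its base change along $p$ is $G\to\operatorname{Spec}\Gamma(G,\mathcal O)$, whose sheaf of relative differentials is $s^*\Omega_\phi$. Restricting along $e$ gives $\Omega_\phi=\operatorname{coker}d=0$.

So the representable finite type morphism $\phi$ is unramified. It is separated because the diagonal of $X$ is separated. By Zariski's main theorem, $\phi$ is quasi-affine. Hence $p$ is quasi-affine, $G$ is a quasi-affine scheme, and $X$ has quasi-affine diagonal. ∎

## 8. Proof of Corollary C

**(1)** A descent datum for a faithfully flat ring map lies in a quasi-compact open substack $U\subset X$. By Theorem A, $U\simeq U^{\rm der}$, which is an fpqc sheaf.

**(2)** We follow the deduction of algebraization from duality in [Bh] and [BHL]. A compatible system of points lies in a single quasi-compact open substack, so assume $X$ is qcqs. The assertion passes from the target of an affine morphism to its source. By the proof of Lemma 3.3, we may therefore assume $X$ is noetherian.

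Write $\mathcal P(-)$ for the $\infty$-category of connective pseudo-coherent complexes, and let $R'$ be any ring. We have $D(R')_{\ge0}=\lim_nD(R')_{[0,n]}$. A right exact functor from $\mathcal P(X)$ or $D(X)_{\ge0}$ to $D(R')_{[0,n]}$ factors uniquely through the symmetric monoidal localization $\tau_{\le n}$. By (Q7), $D(X)_{[0,n]}=\operatorname{Ind}(\mathcal P(X)_{[0,n]})$.

Restriction therefore identifies $X^{\rm der}(R')$ with the space of right exact symmetric monoidal functors $\mathcal P(X)\to D(R')_{\ge0}$. By Theorem A these are all pullbacks, so they land in $\mathcal P(R')$. Thus $X(R')$ is the space of right exact symmetric monoidal functors $\mathcal P(X)\to\mathcal P(R')$.

The assertion now follows from the equivalence $\mathcal P(R)\simeq\lim\mathcal P(R/I^n)$, valid for every $I$-adically complete ring $R$ [BHL].

**(3)** We run the induction of [HR], using Theorem A in place of excellence. By smooth descent, assume $T=\operatorname{Spec}R$. Let $X^c(R)\subset X^{\rm ab}(R)$ consist of the functors that preserve coherent sheaves. We must show that $X(R)\simeq X^c(R)$.

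By (Q3) and noetherian induction, there are open substacks $\emptyset=U_0\subset\dots\subset U_r=X$ whose reduced successive differences have affine diagonal. We induct on $r$. Let $\mathcal I$ be the ideal of the reduced complement of $U_{r-1}$. Each $V(\mathcal I^n)$ has affine diagonal, since affineness is insensitive to nilpotent thickenings.

An object $F$ of either side determines an ideal $I\subset R$ by $F(\mathcal O/\mathcal I)=R/I$. Fix $I$, and over each noetherian $R$-scheme consider only the objects whose ideal is generated by $I$. Let $\widehat R$ be the $I$-adic completion. Let $V\subset\operatorname{Spec}R$ and $\widehat V\subset\operatorname{Spec}\widehat R$ be the complements of $V(I)$.

On these objects, the comparison map is an equivalence:

- over $R/I^n$, by Lemma 3.1 and Theorem B for $V(\mathcal I^n)$;
- over $\widehat R$, by part (2) and $\mathrm{Coh}(\widehat R)=\lim\mathrm{Coh}(R/I^n)$;
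- over $V$ and $\widehat V$, by Lemma 3.2 and induction, since coherent sheaves on $U_{r-1}$ extend to $X$.

Formal gluing [Bh, §5] gives
$$D(R)\simeq D(\widehat R)\times_{D(\widehat V)}D(V).$$
The map $\operatorname{Spec}\widehat R\sqcup V\to\operatorname{Spec}R$ is faithfully flat. So the same formula holds for connective objects and for coherent sheaves, and the condition on the ideal can be checked on this cover.

Hence $X^c(R)$ is the fibre product of the values of $X^c$ on $\widehat R$ and $V$ over its value on $\widehat V$. By Theorem A, the same holds for $X(R)$. The comparison map is therefore an equivalence over $R$. ∎
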